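# Weak KPZ universality for arbitrary local perturbations of the symmetric exclusion process

Claude

*Autonomous unpublished manuscript*

**Abstract.** We perturb a finite-range symmetric exclusion process on $N$ sites by an arbitrary local, translation-invariant, conservative dynamics of relative strength $N^{-1/2}$. We prove that the height function converges to the KPZ equation, at every density and from every sequence of initial data whose rescaled height converges uniformly. No invariant measure, gradient condition, duality or monotonicity is assumed. This is the analogue for particle systems of the Hairer–Quastel theorem, and it proves the critical case of a prediction stated by Yang. The main tool is an explicit Gibbs measure that is invariant to high order.

## 1. Introduction

### 1.1. The result

Let $\mathbb T_N=\mathbb Z/N\mathbb Z$, $\mathbb T=\mathbb R/\mathbb Z$ and $\varepsilon=N^{-1/2}$. Let $\Omega_N\subset\{0,1\}^{\mathbb T_N}$ be the set of configurations with $\rho_NN$ particles, where $\rho_N\to\rho\in(0,1)$. Write $\tau_x$ for the shift and $E_\theta$ for expectation under the Bernoulli product measure of density $\theta$. A permutation $\pi$ of sites acts by $(\pi\eta)_{\pi(y)}=\eta_y$. Put $\nabla_\pi f(\eta)=f(\pi\eta)-f(\eta)$, and write $\nabla_{x,y}$ when $\pi$ is a transposition.

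Fix $m\ge1$, the window $I=\{-m,\dots,m\}$, and an even function $p\ge0$ supported in $I\setminus\{0\}$ with $p(1)>0$. For each permutation $\pi$ of $I$, let $d^N_\pi:\{0,1\}^I\to\mathbb R$ be functions converging to some $d_\pi$, and let $\pi_x$ be the translate of $\pi$ to $x+I$. The generator is

$$L=S+\varepsilon\mathcal A,\qquad S=\sum_x\sum_{z>0}p(z)\nabla_{x,x+z},\qquad \mathcal A=\sum_x\sum_\pi(\tau_xd^N_\pi)\nabla_{\pi_x}.$$

The move $\pi$ thus has rate $c_\pi=p_\pi+\varepsilon d_\pi^N$, where $p_\pi=p(z)$ if $\pi=(0\ z)$ with $z>0$, and $p_\pi=0$ otherwise. **Our only further assumption is that $c_\pi\ge0$ for large $N$.** This allows configuration-dependent drifts, longer jumps and simultaneous moves of several particles.

The height function $H_t:\mathbb T_N\to\mathbb R$ satisfies

$$H_t(x)-H_t(x-1)=\bar\eta_x(t):=\eta_x(t)-\rho_N,\qquad H_t(0)\in\mathbb Z.$$

At each move, $H_t(x)$ decreases by the net number of particles crossing the bond $(x,x+1)$ to the right. We interpolate linearly in space. Define

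$$D=\sum_{z>0}z^2p(z),\qquad\chi=\rho(1-\rho),\qquad J(\theta)=E_\theta\Big[\sum_\pi d_\pi(\eta)\sum_{y\in I}(\pi(y)-y)\eta_y\Big],$$

and define $J_N$ in the same way from $d^N_\pi$.

**Theorem.** *There are deterministic constants*

$$v_N=N^{1/2}J_N'(\rho_N)+O(1),\qquad C_N=NJ_N(\rho_N)+O(N^{1/2}),$$

*depending only on $N$, the rates and $\rho_N$, with the following property. Suppose that $\varepsilon H_0(N\cdot)$ converges in law in $C(\mathbb T)$ to $\mathfrak h_0$. Then for every $T$ the field*

$$\mathfrak h^N(t,x)=\varepsilon H_{N^2t}\big(N(x+v_Nt)\big)+C_Nt$$

*converges in law, in the Skorokhod space of $C(\mathbb T)$-valued paths on $[0,T]$, to the Cole–Hopf solution of*

$$\partial_t\mathfrak h=D\,\partial_x^2\mathfrak h-\tfrac12J''(\rho)(\partial_x\mathfrak h)^2+\sqrt{2D\chi}\,\xi,\qquad\mathfrak h(0)=\mathfrak h_0 .$$

Here $\xi$ is space-time white noise independent of $\mathfrak h_0$. To define the solution, put $\lambda=-J''(\rho)/(2D)$ and $\mathsf e_\lambda(h)=\int_0^he^{\lambda x}dx$. Then $Y=\mathsf e_\lambda(\mathfrak h)$ is the unique solution of the Itô equation

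$$\partial_tY=D\,\partial_x^2Y+\sqrt{2D\chi}\,(1+\lambda Y)\,\xi,\qquad Y(0)=\mathsf e_\lambda(\mathfrak h_0).\tag{1.1}$$

The function $1+\lambda Y$ is continuous and strictly positive [Mu], so $\mathfrak h$ is well defined. The case $\lambda=0$ is included.

For example, let a particle at $x$ jump left at rate $1$ and right at rate $1+\varepsilon\eta_{x-1}\eta_{x+2}$. Bernoulli measures are not invariant for this model. The theorem applies with $J(\theta)=\theta^3(1-\theta)$.

### 1.2. Previous results

Bertini and Giacomin [BG] derived the KPZ equation from ASEP, using an exact microscopic Cole–Hopf transform. Dembo and Tsai [DT] and Yang [Y1, Y2, Y3] extended this to certain longer-range, slow-bond and speed-change models, all with product invariant measures.

The energy solution method [GJ, GJS, GP] covers many models at or near an explicit stationary state. A recent example with an explicit non-product state is [GRS]. Hairer and Quastel [HQ] proved universality for a class of SPDEs on the torus using regularity structures, and [HMW] applies that theory to a weakly asymmetric simple exclusion process.

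Our starting point is [Y2], which sets the goal of a method for non-integrable, non-stationary systems that does not depend on knowing the invariant measure. To our knowledge, the best result for bulk dynamics with unknown invariant measure is Yang's later paper [Y4]. It considers nearest-neighbour rates

$$\tfrac12N^2\pm\tfrac12N^{3/2}\pm\tfrac12N^{\alpha}\mathfrak d(\tau_x\eta)$$

at half filling, with $\mathfrak d$ an arbitrary local function. It proves convergence for $\alpha=1$, from data converging in every Hölder space of exponent below $1/2$. In that case $\mathfrak d$ is too weak to affect the nonlinearity.

The same paper states the prediction that convergence holds up to the critical value $\alpha=3/2$, where $\mathfrak d$ changes the coefficient of $(\partial_x\mathfrak h)^2$. It expects its method to reach $\alpha<5/4$ and describes an obstruction at $5/4$.

Our theorem gives convergence for every $\alpha\le3/2$ and identifies the nonlinearity at $\alpha=3/2$. It also allows every density, general local moves, and initial data with no Hölder regularity. As in [HQ, Y4], we work on the torus. We do not treat spatial defects, or symmetric rates that depend on the configuration at leading order.

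### 1.3. Method

Relative to a Bernoulli measure, the entropy produced in time $N^2$ is of order $N^2$. We construct a Gibbs measure $\nu$ for which it is $O(N^{1-\delta})$. This is enough to control the error terms in the Cole–Hopf transform.

The potential of $\nu$ solves Poisson equations for finitely many exclusion particles. It decays fast for the following reason: **a nonconstant harmonic polynomial on $\mathbb R^n$ that is symmetric and invariant under diagonal translations has degree at least three.**

Several ideas come from earlier work:

- Non-invariant reference measures are used in [Ya1, JM], and references with two-body corrections in [BD].
- The first-order correction is the classical McLennan ansatz for weakly driven systems.
- The compactness argument of Section 3 is in the style of Avellaneda and Lin [AL].
- Multiscale conditioning comes from [CY, GJ]. Its combination with the Cole–Hopf transform, including the shift of supports and the use of height regularity, comes from [Y2, Y3, Y4].

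We use two known inequalities for the uniform measure on configurations with a given number of particles in an interval of length $R$. With a universal constant $C$,

$$\operatorname{Var}(g)\le\frac CR\sum_{x,y}E(\nabla_{x,y}g)^2,\qquad \operatorname{Ent}(g^2)\le CR^2\sum_xE(\nabla_{x,x+1}g)^2.\tag{1.2}$$

See [DS] and [Ya2], respectively. Both inequalities tensorize.

Throughout, $N$ is large. Constants $C,c>0$ may depend on the model, and later on two parameters $T$ and $K$. They do not depend on $N$, on length scales or on the configuration.

## 2. Polynomials and weak Gibbs measures

A *polynomial* is a finite sum $f=\sum_Af(A)\eta_A$, where $A\subset\mathbb Z$ and $\eta_A=\prod_{x\in A}\eta_x$. Set

$$\langle A\rangle=1+\max_{x\in A}|x|,\qquad\|f\|_\kappa=\sum_A|f(A)|\langle A\rangle^\kappa,\qquad\Sigma f=\sum_{x\in\mathbb T_N}\tau_xf,$$

with $\langle\emptyset\rangle=1$. For $\kappa\ge0$ these norms are submultiplicative and dominate the supremum norm. All our polynomials have bounded degree and range $o(N)$, so they can be read on $\mathbb T_N$.

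Call $f$ *centred* if $E_\theta f=0$ for all $\theta$. Equivalently, its coefficients of each degree sum to zero. Call $\phi$ *anchored* if it involves only sets with minimum $0$. An anchored polynomial is the same thing as a finitely supported function on *shapes*, that is, finite sets modulo translation.

For anchored $\phi$, put $\partial_\pi\phi=\nabla_\pi\Sigma\phi$ and $\partial\phi=\partial_{(0\,1)}\phi$. Viewing $\phi$ as a function on shapes,

$$\partial_\pi\phi=\sum_A\big(\phi(\pi A)-\phi(A)\big)\eta_A,\qquad \|\partial_\pi\phi\|_0\le C\,\#(\operatorname{supp}\pi)\,\|\phi\|_0.\tag{2.1}$$

If $\pi$ permutes $I$, writing it as a product of adjacent transpositions gives $\|\partial_\pi\phi\|_\kappa\le C\|\partial\phi\|_\kappa$.

Fix $\ell=N^{2/5}$. A probability measure $\nu\propto e^{\Phi}$ on $\Omega_N$ is *admissible* if $\Phi=\varepsilon\Sigma\phi$, where $\phi$ is anchored, has bounded degree, is supported in $[0,C\ell]$, and satisfies $\|\phi\|_{4/5}\le C$. Let $\mu$ be the uniform measure on $\Omega_N$. Put

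$$\mathcal D_\nu(g)=\sum_x\nu[(\nabla_{x,x+1}g)^2].$$

Let $\Lambda^-_R=\{-R+1,\dots,0\}$ and $\Lambda_R^+=\{1,\dots,R\}$ be the two *halves* of the box $\Lambda_R$. Let $u_R^\pm$ be the average of $\bar\eta$ over $\Lambda_R^\pm$, and put $|u_R|=\max_\pm|u_R^\pm|$. Let $\mathcal F_R$ be generated by $u_R=(u_R^-,u_R^+)$ and the configuration outside $\Lambda_R$. Write $\nu_R$ and $\mu_R$ for the conditional measures given $\mathcal F_R$. Note that $\mathcal F_{2R}\subset\mathcal F_R$.

**Lemma 2.1.** *Let $\nu$ be admissible and $R\le N^{5/7}$.*

*(a) For $x<y$,*
$$\nu[(\nabla_{x,y}g)^2]\le C(y-x)\sum_{x\le z<y}\nu[(\nabla_{z,z+1}g)^2].$$
*The same holds for $\nu_R$ if $x,y$ lie in one half.*

*(b) $\operatorname{Var}_{\nu_R}(g)\le CR^2\sum_z\nu_R[(\nabla_{z,z+1}g)^2]$, where the sum is over bonds inside the two halves.*

*(c) $\nu_R(F)\le(2\mu_R(F))^{1/2}$ for every event $F$.*

*Proof.* (a) Write $(x\ y)$ as the usual product of $2(y-x)-1$ adjacent transpositions. Each partial product acts as a translation on each of at most five arcs partitioning $\mathbb T_N$. The terms $\tau_z\phi$ supported inside an arc are only permuted, so $\Phi$ changes by at most $C\varepsilon\ell\le C$. Cauchy–Schwarz and a change of variables give (a).

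(b) Let $\mathsf B(g)=R^{-1}\sum(\nabla_{x,y}g)^2$, summed over pairs in the same half. By (1.2), $\operatorname{Var}_{\mu_R}(g)\le C\mu_R[\mathsf B(g)]$. By (2.1), $|\nabla_{x,y}\Phi|\le C\varepsilon$.

Subtract a constant from $g$ so that $\mu_R[ge^{\Phi/2}]=0$. Then

$$\mu_R[g^2e^\Phi]\le C\mu_R[\mathsf B(ge^{\Phi/2})]\le C\mu_R[\mathsf B(g)e^\Phi]+C\varepsilon^2R\,\mu_R[g^2e^\Phi].$$

The last term can be absorbed, since $\varepsilon^2R\to0$. Now apply (a).

(c) Similarly, $\operatorname{Var}_{\mu_R}(e^\Phi)\le C\varepsilon^2R\,\mu_R[e^{2\Phi}]$. Hence $\mu_R[e^{2\Phi}]\le2\mu_R[e^\Phi]^2$, and Cauchy–Schwarz gives (c). ∎

## 3. The Poisson equation

**Proposition 3.1.** *For each $n_0$ there is $C_0$ with the following property. Let $w$ be a centred polynomial of degree at most $n_0$, supported in $[-R,R]$, where $1\le R\le\ell/C_0$. Then there are anchored polynomials $\phi$ and $r$, of degree at most $n_0$ and supported in $[0,C_0\ell]$, such that $r$ is centred and*

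$$S\Sigma\phi+\Sigma w=\Sigma r,\qquad \|\phi\|_{4/5}+\|\partial\phi\|_{9/5}+\ell^{14/5}\|r\|_0\le C_0R^{C_0}\|w\|_0 .$$

*Proof.* The operator $S$ preserves degree, so we treat each degree $n$ separately. Since $w$ is centred, degrees $0$ and $1$ contribute nothing to $\Sigma w$. Let $n\ge2$ and normalize $\|w\|_0\le1$.

Let $X$ be the set of shapes with $n$ points. Translating each monomial turns $w$ into a function on $X$ with sum zero. For finitely supported $\psi$ on $X$ we have $S\Sigma\psi=\Sigma(S\psi)$, where

$$S\psi(A)=\sum_{x\in A,\ x'\notin A}p(x'-x)\big[\psi((A\setminus\{x\})\cup\{x'\})-\psi(A)\big].$$

This operator is symmetric for counting measure on $X$. Let $\mathcal E$ be its Dirichlet form.

Any two shapes in the support of $w$ are joined by at most $CR$ moves. Hence $|\sum_Xwv|\le C(R\,\mathcal E(v,v))^{1/2}$. Apply the Riesz theorem in the space of *all* finite-energy functions modulo constants. It gives $\psi$ with

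$$\mathcal E(\psi,v)=\sum_Xwv\quad\text{for all finite-energy }v,\qquad\mathcal E(\psi,\psi)\le CR.\tag{3.1}$$

In particular, $S\psi=-w$.

*Step 1: test functions.* Let $\mathsf H=\{y\in\mathbb R^n:\sum y_i=0\}$. For $A=\{x_1<\dots<x_n\}$, let $y(A)$ be the orthogonal projection of $(x_1,\dots,x_n)$ onto $\mathsf H$. Then $|y(A)|\asymp\operatorname{diam}A$.

Let $\zeta$ be a smooth function on $\mathsf H$ that is symmetric under permutations of coordinates and constant near infinity. Put $\zeta_t(A)=\zeta(y(A)/t)$. One move changes $\zeta_t$ by $O(t^{-1})$. Moreover,

$$S\zeta_t=O(t^{-2}),\qquad S\zeta_t(A)=Dt^{-2}(\Delta\zeta)(y(A)/t)+O(t^{-3})\ \text{ if all gaps of $A$ exceed }m.\tag{3.2}$$

The second statement is Taylor's formula for independent particles. For the first, note that the suppressed jumps come in pairs $x_i\to x_j$ and $x_j\to x_i$. By symmetry, a pair contributes a multiple of

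$$\zeta_t(x_j,x_j)+\zeta_t(x_i,x_i)-\zeta_t(x_i,x_j)-\zeta_t(x_j,x_i),$$

where the other coordinates are omitted. This mixed second difference is $O(t^{-2})$.

*Step 2: decay of energy.* Let $\mathcal E_t(\psi)$ be the part of the energy carried by moves within $\{|y(A)|\ge t\}$. Say that a finite-energy function $\psi$ has property $P_t$ if $\mathcal E(\psi,v)=0$ for every finite-energy $v$ vanishing on $\{|y(A)|\le t\}$.

We claim that there are $k\ge8$ and $t_0$, depending only on $n$ and $p$, such that

$$t\ge t_0\text{ and }P_t\quad\Longrightarrow\quad\mathcal E_{3kt}(\psi)\le(3k)^{-n-14/5}\,\mathcal E_t(\psi).\tag{3.3}$$

Take any sequence $t_i\to\infty$ and functions $\psi_i$ with property $P_{t_i}$, normalized by $\mathcal E_{t_i}(\psi_i)=t_i^{n-3}$. Transfer $\psi_i$ to $\mathbb Z^n$ by

$$z\longmapsto\psi_i(\{z_{(1)}+1,\dots,z_{(n)}+n\}),$$

where $z_{(1)}\le\dots\le z_{(n)}$ are the ordered coordinates. This function is symmetric and descends to the projection of $\mathbb Z^n$, which is a lattice in $\mathsf H$. Neighbouring lattice points give shapes that differ by one nearest-neighbour move.

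Rescale by $t_i$ and interpolate. The resulting functions have Dirichlet integral at most $C$ on $\{|y|>2\}$. By the Poincaré and Rellich theorems, after subtracting constants, a subsequence converges in $L^2_{\rm loc}(|y|>2)$ to a symmetric function $u$ with $\int_{|y|>2}|\nabla u|^2\le C$. When $n=2$, evenness allows the same constant on both half-lines.

Let $\zeta$ be as in Step 1 and vanish near $\{|y|\le2\}$. Property $P_{t_i}$ gives $\sum_X\psi_iS\zeta_{t_i}=0$. Shapes with a gap at most $m$ form a fraction $O(1/t_i)$ of the relevant annulus. They are negligible by (3.2) and the local $L^2$ bound. Therefore

$$\int u\,\Delta\zeta=0 .$$

Taking $\zeta$ compactly supported, and using the symmetry of $u$, shows that $u$ is harmonic. Taking $\zeta$ radial and equal to $1$ near infinity shows that $u$ has zero flux through spheres. So its spherical mean is a constant $c_0$.

Expand $u-c_0$ in spherical harmonics. Finite energy excludes growing modes, and the decaying mode of degree $j$ has size $|y|^{3-n-j}$. On $\mathsf H$ there is no nonzero symmetric linear form. Every symmetric quadratic form is a multiple of $|y|^2$, which is not harmonic. Hence only degrees $j\ge3$ occur, and

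$$|u(y)-c_0|\le C|y|^{-n}\qquad(|y|\ge4).\tag{3.4}$$

For $n=2$ we simply have $u=c_0$.

Now let $\zeta$ be radial, equal to $0$ on $\{|y|\le1\}$ and to $1$ on $\{|y|\ge2\}$. Testing $P_{t_i}$ with $\zeta_{kt_i}^2(\psi_i-c_0)$ gives the Caccioppoli inequality

$$\mathcal E_{3kt_i}(\psi_i)\le C(kt_i)^{-2}\sum_{kt_i/2\le|y(A)|\le3kt_i}(\psi_i(A)-c_0)^2 .$$

By (3.4), along the subsequence,

$$\limsup_i\frac{\mathcal E_{3kt_i}(\psi_i)}{\mathcal E_{t_i}(\psi_i)}\le C_1k^{-n-3},$$

where $C_1$ depends only on $n$ and $p$. Choose $k$ with $C_1k^{-n-3}<(3k)^{-n-14/5}$. Then (3.3) follows by contradiction.

*Step 3: summability.* The function $\psi$ in (3.1) has property $P_t$ for $t\ge CR$. Iterating (3.3) gives $\mathcal E_t(\psi)\le CR^Ct^{-n-14/5}$.

There are $O(t^{n-1})$ moves with $t\le|y(A)|\le2t$. By Cauchy–Schwarz, their increments have absolute sum at most $CR^Ct^{-19/10}$. Summing over dyadic $t$ gives

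$$\sum_{\text{moves }A\to A'}(\operatorname{diam}A)^{9/5}|\psi(A')-\psi(A)|\le CR^C.\tag{3.5}$$

Let $A^{(j)}$ be $A$ with its rightmost point moved $j$ steps to the right. By (3.5), $\psi(A^{(j)})$ converges as $j\to\infty$. The limit is unchanged by a move of one of the other points, since increments tend to zero at infinity. So the limit does not depend on $A$, and we subtract it from $\psi$. Then

$$|\psi(A)|\le\sum_{j\ge0}|\psi(A^{(j+1)})-\psi(A^{(j)})|.$$

A shape $A'$ equals $A^{(j)}$ for at most $\operatorname{diam}A'$ shapes $A$, none of larger diameter. So (3.5) gives $\|\psi\|_{4/5}\le CR^C$.

*Step 4: truncation.* With the radial $\zeta$ used last, set $\phi=(1-\zeta_\ell)\psi$ and $r=S\phi+w$. Then $r$ has sum zero and is supported where $\operatorname{diam}A\asymp\ell$. By the product rule and (3.2),

$$|r(A)|\le C\ell^{-2}|\psi(A)|+C\ell^{-1}\sum_{A\to A'}|\psi(A')-\psi(A)| .$$

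Step 3 now gives $\|r\|_0\le CR^C\ell^{-14/5}$, together with the stated bounds on $\phi$ and $\partial\phi$. ∎

## 4. An almost invariant measure

**Proposition 4.1.** *There are $\delta\in(0,1/10]$ and admissible measures $\nu$ such that, for every $g$,*

$$\langle g,Lg\rangle_\nu\le-c\,\mathcal D_\nu(g)+N^{-1-\delta}\|g\|_{L^2(\nu)}^2 .\tag{4.1}$$

*Proof. Step 1: divergences.* Put $A^\circ=\{0,\dots,\#A-1\}$. A centred polynomial $r$ equals $\sum_Ar(A)(\eta_A-\eta_{A^\circ})$. Moving the points of $A\setminus A^\circ$ to $A^\circ\setminus A$ one at a time gives a representation

$$r=\sum_ia_if_i,\qquad f_i=\eta_{B_i}(\eta_{x_i}-\eta_{y_i}),\quad x_i,y_i\notin B_i,$$

with $\sum|a_i|\le C\|r\|_0$ and $\sum|a_i||x_i-y_i|\le C\|r\|_1$.

For a translation-invariant $\Phi$ define

$$r[\Phi]=\tfrac12\sum_ia_if_i\big(1+e^{\nabla_{x_i,y_i}\Phi}\big).$$

Since $f_i$ is odd under $(x_i\ y_i)$, every function $F$ satisfies

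$$\sum_\eta r[\Phi]\,Fe^\Phi=-\tfrac12\sum_ia_i\sum_\eta f_i\,(\nabla_{x_i,y_i}F)\,e^\Phi .\tag{4.2}$$

If $\nu\propto e^\Phi$ is admissible, then (4.2), Cauchy–Schwarz and Lemma 2.1(a) give

$$\big|\nu\big[g^2\,\Sigma r[\Phi]\big]\big|\le CN^{1/2}\|r\|_1\,\|g\|_{L^2(\nu)}\mathcal D_\nu(g)^{1/2}.\tag{4.3}$$

*Step 2: expansion.* Keep $N$ fixed and introduce a free parameter $s$. Put $c^s_\pi=p_\pi+sd_\pi^N$ and $\Phi_s=\Sigma(s\phi_1+s^2\phi_2)$. Set

$$V_s=\Sigma\sum_\pi\Big[c^s_\pi(\pi^{-1}\eta)\,e^{\nabla_{\pi^{-1}}\Phi_s}-c_\pi^s(\eta)\Big].$$

Then $\sum_\eta((S+s\mathcal A)F)e^{\Phi_s}=\sum_\eta FV_se^{\Phi_s}$ for every $F$. We will choose $\phi_1,\phi_2$ and centred polynomials $r_1,\dots,r_4$ so that

$$U_s:=V_s-\sum_{k=1}^4s^k\,\Sigma r_k[\Phi_s]$$

is $O(s^5)$ as $s\to0$.

We have $U_0=0$. With $\phi_3=\phi_4=0$, the coefficient of $s^k$ in $U_s$ is

$$\Sigma w_k+S\Sigma\phi_k-\Sigma r_k .$$

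Here $w_k$ is the polynomial obtained by expanding the exponentials and keeping the terms that involve only $\phi_j,r_j$ with $j<k$.

Once the lower coefficients vanish, $w_k$ is centred. To see this, temporarily set $\phi_j=r_j=0$ for $j\ge k$. Take for $F$ the Bernoulli weight, which depends only on the number of particles. The identity for $V_s$ and (4.2) give $E_\theta[U_se^{\Phi_s}]=0$ for all $s$. The coefficient of $s^k$ in this identity is $NE_\theta w_k$.

*Step 3: choice of the coefficients.* The polynomial $w_1$ has bounded range and norm. Proposition 3.1 gives $\phi_1$ and $r_1$ with

$$\|\phi_1\|_{4/5}+\|\partial\phi_1\|_{9/5}\le C,\qquad\|r_1\|_0\le C\ell^{-14/5}.$$

The terms of $w_2$ coming from $V_s$ are local functions times one or two factors $\partial_\pi\phi_1$, where $\pi$ permutes $I$. The terms coming from $r_1[\Phi_s]$ have range $O(\ell)$, and their $\|\cdot\|_0$-norm is $O(\ell^{-14/5})$ by (2.1). Hence $\|w_2\|_{9/5}\le C$.

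Let $R=N^b$, with $b>0$ so small that $C_0R^{C_0}\le N^{1/100}$ for the degree of $w_2$. Put

$$w_2''=\sum_{\langle A\rangle>R}w_2(A)(\eta_A-\eta_{A^\circ}).$$

Then $w_2''$ is centred and $\|w_2''\|_1\le CR^{-4/5}$. Apply Proposition 3.1 to $w_2-w_2''$ to get $\phi_2$ and a remainder $r$, and set $r_2=r+w_2''$. Then

$$\|\phi_2\|_{4/5}\le CN^{1/100},\qquad\|r_2\|_1\le CN^{-4b/5}.$$

Finally take $r_3=w_3$ and $r_4=w_4$. These have range $O(\ell)$, and their $\|\cdot\|_0$-norms are at most $CN^{2/100}$ by (2.1).

*Step 4: conclusion.* The measure $\nu\propto e^{\Phi_\varepsilon}$ is admissible. For $0\le s\le\varepsilon$, all exponents appearing in $U_s$ are bounded, and their $s$-derivatives are $O(N^{1/100})$. Taylor's formula gives

$$\|U_\varepsilon\|_\infty\le CN\varepsilon^5N^{7/100}\le N^{-7/5}.$$

Since $\ell=N^{2/5}$, the bounds of Step 3 give $\sum_k\varepsilon^k\|r_k\|_1\le CN^{-1-\delta}$ for some $\delta\in(0,1/10]$. By (4.3),

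$$\nu[L(g^2)]=\nu[V_\varepsilon g^2]\le CN^{-1/2-\delta}\|g\|\,\mathcal D_\nu(g)^{1/2}+N^{-7/5}\|g\|^2 .$$

Finally,

$$2\langle g,Lg\rangle_\nu=\nu[L(g^2)]-\sum_{x,\pi}\nu[(\tau_xc_\pi)(\nabla_{\pi_x}g)^2].$$

The last sum is at least $\frac12p(1)\mathcal D_\nu(g)$. Young's inequality gives (4.1). ∎

**Lifting to heights.** Let $\mathcal H$ be the countable set of height functions, with the infinite measure $\hat\nu(H)=\nu(\eta(H))$. The moves act on $\mathcal H$, and (4.1) also holds for $\hat\nu$.

Indeed, for $g\in L^2(\hat\nu)$ put $\bar g(\eta)^2=\sum_{H:\eta(H)=\eta}g(H)^2$. Then $\hat\nu[L(g^2)]=\nu[L(\bar g^2)]$. Also $\mathcal D_\nu(\bar g)\le\mathcal D_{\hat\nu}(g)$, by the triangle inequality in $\ell^2$. So Step 4 applies unchanged.

## 5. The microscopic heat equation

From now on, $\nu$ is the measure of Proposition 4.1, written as $\nu\propto e^{\varepsilon\Sigma\phi}$.

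**Lemma 5.1.** *Let $f$ be a bounded function of $\eta_0,\dots,\eta_{4m}$. There is a polynomial $Q_f$ in two variables, independent of $R$ and with degree and coefficients bounded uniformly in $N$, such that*

$$\nu_R[f]=\mu_R[f]+\varepsilon Q_f(u_R)+O(R^{-3/2}),\qquad4m\le R\le N^{5/7}.$$

*Proof.* Given a set $A$, list $A\cap\Lambda_R$ as $x_1,\dots,x_j$. Sample distinct points $y_1,\dots,y_j$ uniformly, with $y_i$ in the same half as $x_i$. Let $\pi$ be a permutation of these points that preserves the halves and sends each $x_i$ to $y_i$. When all $2j$ points are distinct, take $\pi=\prod_i(x_i\ y_i)$. Write $\mathsf E$ for the average over the sample.

We have $\mathsf E\,\eta_{\pi A}=\mu_R[\eta_A]$ identically. A change of variables therefore gives

$$\mu_R[\eta_A]=\nu_R\big[\eta_A\,\mathsf Ee^{\varepsilon\partial_\pi\phi}\big].$$

Define linear maps by $T_k\eta_A=\mathsf E[\eta_A(\partial_\pi\phi)^k]/k!$. By (2.1), on polynomials of bounded degree, they are bounded in $\|\cdot\|_0$ and keep the degree bounded. Every such polynomial $F$ satisfies

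$$\nu_R[F]=\mu_R[F]-\varepsilon\nu_R[T_1F]-\varepsilon^2\nu_R[T_2F]+O(\varepsilon^3\|F\|_0).$$

Iterating,

$$\nu_R[f]=\mu_R[f]-\varepsilon\mu_R[T_1f]+\varepsilon^2\mu_R[(T_1^2-T_2)f]+O(\varepsilon^3).\tag{5.1}$$

Let $A\subset[0,4m]$. Since $\partial_\pi\phi$ is linear in $\phi$, each of $T_1\eta_A$, $T_2\eta_A$ and $T_1^2\eta_A$ is a sum over one or two anchored sets, with weights $\phi(B)$ or $\phi(B)\phi(B')$. Fix these sets, and put $b=\langle B\rangle$ or $b=\langle B\rangle\langle B'\rangle$ accordingly.

Only boundedly many translates of $B$ or $B'$ meet the support of each sampled permutation. So the corresponding term is an average, over boundedly many sampled points, of a bounded linear combination of boundedly many monomials $\eta_{A'}$.

Outside an event of probability $O(b/R)$, the sampled points are farther than a large multiple of $b$ from each other, from $0$ and from $\pm R$. Each $A'$ then lies in $\Lambda_R$ and consists of separate clusters around $0$ and around the sampled points. The forms of these clusters do not depend on the positions of the points or on $R$. Hence neither do the numbers $n_\pm=\#(A'\cap\Lambda^\pm_R)$. Moreover,

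$$\mu_R[\eta_{A'}]=(\rho_N+u_R^-)^{n_-}(\rho_N+u_R^+)^{n_+}+O(R^{-1}).$$

So the $\mu_R$-expectation of our term is a polynomial in $u_R$, independent of $R$ and with bounded degree and coefficients, plus an error $O(\min\{1,b/R\})=O((b/R)^{4/5})$.

Sum over $B$ and $B'$, using $\|\phi\|_{4/5}\le C$. The total error in (5.1) is $O(\varepsilon R^{-4/5}+\varepsilon^3)$. This is $O(R^{-3/2})$ because $R\le N^{5/7}$. ∎

Put $\lambda_N=-J_N''(\rho_N)/(2D)$. For a constant $\gamma$ to be chosen, let

$$h_t=\varepsilon H_t+\gamma t,\qquad Y_t=\mathsf e_{\lambda_N}(h_t),\qquad W_t=e^{\lambda_Nh_t}=1+\lambda_NY_t .$$

**Proposition 5.2.** *One can choose $\gamma=\varepsilon^2J_N(\rho_N)+O(\varepsilon^3)$ so that*

$$dY_t(x)=\Big[\mathcal KY_t(x)+\varepsilon^2W_t(x-2m)\,\tau_{x-2m}w+\varepsilon^3\big(G_t(x-2m)-G_t(x)\big)\Big]dt+dM_t(x),\tag{5.2}$$

*with the following ingredients.*

- *$M(x)$ is the Dynkin martingale, and $|G_t(x)|\le CW_t(x)$.*
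- *$\mathcal K$ generates a random walk with rates $p(z)+O(\varepsilon)\mathbf 1_{|z|=1}$ and mean velocity $-\mathsf v$, where $\mathsf v=\varepsilon J_N'(\rho_N)+O(\varepsilon^2)$.*
- *$w$ is a bounded function of $\eta_0,\dots,\eta_{4m}$ satisfying*

$$|\nu_R[w]|\le C\big(|u_R|^3+R^{-3/2}\big),\qquad4m\le R\le N^{5/7}.\tag{5.3}$$

The constants in the theorem are $v_N=N\mathsf v$ and $C_N=N^2\gamma$.

*Proof.* In this proof, $J_N$ and its derivatives are evaluated at $\rho_N$ unless an argument is shown. Let $\Delta_pF(x)=\sum_zp(z)(F(x+z)-F(x))$. Telescoping gives $SH(x)=\Delta_pH(x)$.

Use $\mathsf e_{\lambda_N}(h+a)-\mathsf e_{\lambda_N}(h)=e^{\lambda_Nh}\mathsf e_{\lambda_N}(a)$ and expand to second order. This gives

$$LY(x)=\Delta_pY(x)-\varepsilon J_N'\,\big(Y(x+1)-Y(x)\big)-\varepsilon^2J_NW(x)+\varepsilon^2W(x)\,\tau_x(f_0+\varepsilon f_1).$$

Here $f_0$ and $f_1$ are bounded functions of $\eta_{1-2m},\dots,\eta_{2m}$, and

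$$f_0=\mathcal AH(0)+J_N+J_N'\bar\eta_1+\frac{\lambda_N}2\Big[\sum_{z>0}p(z)\sum_{y=1-z}^0(\eta_{y+z}-\eta_y)^2-\sum_zp(z)\big(H(z)-H(0)\big)^2\Big].$$

Under $E_{\rho_N+u}$, the first term has mean $-J_N(\rho_N+u)$ and the bracket has mean $-2Du^2$. By the choice of $\lambda_N$,

$$E_{\rho_N+u}f_0=O(|u|^3).\tag{5.4}$$

Next, $W(x)=W(x-2m)\exp(\lambda_N\varepsilon\sum_{y=x-2m+1}^x\bar\eta_y)$. Hence

$$W(x)\,\tau_x(f_0+\varepsilon f_1)=W(x-2m)\,\tau_{x-2m}f,\qquad f=\tau_{2m}f_0+\varepsilon f_2,$$

where $f$ and $f_2$ are bounded functions of $\eta_1,\dots,\eta_{4m}$.

Let $F$ be any bounded function of these variables. Put $\Psi(\theta)=E_\theta F$ and $\theta=\rho_N+u_R^+$. Evaluating on monomials gives

$$\mu_R[F]=\Psi(\theta)-\frac{\theta(1-\theta)}{2R}\Psi''(\theta)+O(R^{-2}).$$

Combine this with (5.4) and Lemma 5.1. We obtain $\nu_R[f]=\varepsilon Q(u_R)+O(|u_R|^3+R^{-3/2})$, where the polynomial $Q$ is independent of $R$ and has bounded degree and coefficients.

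Let $b_\pm$ be the partial derivatives of $Q$ at $0$. Set

$$b_0=Q(0)-\varepsilon b_-Q_{\eta_0}(0)-\varepsilon b_+Q_{\eta_1}(0),\qquad w=f-\varepsilon(b_0+b_-\bar\eta_0+b_+\bar\eta_1).$$

Applying Lemma 5.1 to $\eta_0$ and $\eta_1$ gives

$$|\nu_R[w]|\le C\big(\varepsilon|u_R|^2+\varepsilon^2|u_R|+|u_R|^3+R^{-3/2}\big).$$

This implies (5.3), since $\varepsilon\le R^{-1/2}$.

Put $G(x)=W(x)(b_0+b_-\bar\eta_x+b_+\bar\eta_{x+1})$. We have

$$Y(x+1)-Y(x)=W(x)\,\mathsf e_{\lambda_N}(\varepsilon\bar\eta_{x+1}),\qquad Y(x-1)-Y(x)=W(x)\,\mathsf e_{\lambda_N}(-\varepsilon\bar\eta_x).$$

Every function of one occupation variable is affine. So there are bounded constants $b_0',b_\pm'$ such that, exactly,

$$\varepsilon^3G(x)=\varepsilon^3b_0'W(x)+\varepsilon^2\sum_\pm b'_\pm\big(Y(x\pm1)-Y(x)\big).$$

Take $\gamma=\varepsilon^2J_N-\varepsilon^3b_0'$, and collect all the difference operators acting on $Y$ into $\mathcal K$. ∎

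## 6. A Boltzmann–Gibbs estimate

By conditioning and Skorokhod representation, it suffices to prove the theorem for deterministic initial data with $\varepsilon H_0(N\cdot)\to\mathfrak h_0$ uniformly.

Fix an integer $T$, a number $K>\|\mathfrak h_0\|_\infty+1$, and a small $\omega\in(0,1)$. Constants $C$ do not depend on $\omega$, although the threshold for $N$ may. Put

$$a=\delta/10\le1/100,\qquad\Gamma=N^{a/50}.$$

A height function $H$ is *regular at time $t$* if $h=\varepsilon H+\gamma t$ satisfies $\|h\|_\infty\le K+1$ and

$$|h(x+r)-h(x)|\le2\big(\Gamma\sqrt{r/N}+\omega r/\sqrt t\,\big)\qquad(x\in\mathbb T_N,\ 1\le r\le N).$$

In that case, for all $x$ and $R$,

$$|\tau_xu_R|\le2\big(\Gamma R^{-1/2}+\omega\sqrt{N/t}\,\big).\tag{6.1}$$

We use the scales $R=2^jR_0$, where $R_0=4m$. For $t\le TN^2$, let $R(t)$ be the largest scale not exceeding $\max\{N^a,(t/N)^{7/10}\}$. Then $R(t)\le N^{5/7}$.

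Write $w^R=\nu_R[w]$. If $2R\le N^a$, put $X_R=w^R-w^{2R}$. Otherwise put

$$\hat w^R=w^R\mathbf 1_{\{|u_R|\le5\Gamma R^{-1/2}\}},\qquad X_R=\mathbf 1_{\{|u_{2R}|\le4\Gamma R^{-1/2}\}}\big(\hat w^R-\nu_{2R}[\hat w^R]\big).$$

In both cases $\nu_{2R}[X_R]=0$. In the first case $|X_R|\le C$. In the second, $|X_R|\le C\Gamma^3R^{-3/2}$ by (5.3). Define

$$\mathcal X_x(t,H)=W(x)\mathbf 1_{\{|h(x)|\le K+1\}}\;\tau_x\Big(w-w^{R_0}+\sum_{2R\le R(t)}X_R\Big).$$

**Lemma 6.1.** *If $H$ is regular at time $t$, then*

$$\varepsilon^2|W(x)\tau_xw-\mathcal X_x(t,H)|\le\vartheta(t),$$

*where $\vartheta$ is deterministic and satisfies*

$$\int_0^{TN^2}\vartheta(t)\,dt+\sup_{t\le TN^2}t\,\vartheta(t)\le C\omega^2.$$

*Proof.* Suppose that $N^a<2R\le R(t)$. Then $2R\le t/N$, so by (6.1) both indicators in the definition of $X_R$ equal one at $H$.

On $\{|u_{2R}|\le4\Gamma R^{-1/2}\}$, Hoeffding's inequality for sampling without replacement and Lemma 2.1(c) give

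$$\nu_{2R}\big(|u_R|>5\Gamma R^{-1/2}\big)\le Ce^{-c\Gamma^2}.$$

Thus $X_R=w^R-w^{2R}+O(e^{-c\Gamma^2})$ at $H$. The expression defining $\mathcal X_x$ telescopes, leaving the remainder $w^{R(t)}$.

By (5.3) and (6.1), with $\theta=t/N$ we may take

$$\vartheta(t)=\frac CN\Big(\Gamma^3\min\{N^{-3a/2},\theta^{-21/20}\}+\min\{1,\omega^3\theta^{-3/2}\}\Big).$$

The first term contributes at most $C\Gamma^3N^{-a/14}=o(1)$ to the integral and to the supremum. The second contributes at most $C\omega^2$ to each. ∎

Let $\mathcal H_0=\{H\in\mathcal H:|H(0)|\le N^3\}$, and let $\bar\nu$ be $\hat\nu$ restricted to $\mathcal H_0$ and normalized. For a deterministic bounded function $q_s(y)$ put

$$\|q\|^2=\int\sum_yq_s(y)^2\,ds,\qquad\mathcal I(q)=\varepsilon^2\int\sum_yq_s(y)\,\mathcal X_{y-2m}(s,H_s)\,ds .$$

**Proposition 6.2.** *Start the process at time $t'$ with law $\bar\nu$, and let $q$ be supported in $[t',TN^2]$. For every $\Theta\ge N^{1-\delta}$,*

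$$P\big(|\mathcal I(q)|>\varepsilon^2N^{2a}\Theta^{1/2}\|q\|,\ H_{TN^2}\in\mathcal H_0\big)\le2e^{-\Theta}.$$

*Proof.* Let $X$ be bounded with $\nu_R[X]=0$. Condition $\hat\nu$ on $H(x)$ and on all heights at distance at least $R$ from $x$. The conditional law is the translate of $\nu_R$. The prefactor $W(x)\mathbf 1_{\{|h(x)|\le K+1\}}$ is then a bounded constant.

For any $g$,

$$|\nu_R[Xg^2]|\le2\|X\|_\infty\big(\nu_R[g^2]\operatorname{Var}_{\nu_R}(g)\big)^{1/2}.$$

Apply Lemma 2.1(b) and integrate over the conditioning. The term at $x$ is bounded by

$$CR\,\|X\|_\infty\|g\|_{L^2(\hat\nu)}\Big(\sum_{|z-x|<R}\hat\nu[(\nabla_{z,z+1}g)^2]\Big)^{1/2}.$$

Sum over $x$ by Cauchy–Schwarz, which costs a factor $CR^{1/2}$, and then sum over scales. This gives

$$\Big|\hat\nu\Big[g^2\sum_yq_s(y)\mathcal X_{y-2m}(s,\cdot)\Big]\Big|\le F\,\|q_s\|_{\ell^2}\|g\|_{L^2(\hat\nu)}\mathcal D_{\hat\nu}(g)^{1/2},$$

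where $F=C(N^{3a/2}+\Gamma^3\log N)=o(N^{2a})$.

By (4.1) for $\hat\nu$, the quadratic form of $L+\beta\sum_yq_s(y)\mathcal X_{y-2m}$ is at most

$$\big(C\beta^2F^2\|q_s\|_{\ell^2}^2+N^{-1-\delta}\big)\|g\|^2 .$$

These operators are bounded on $L^2(\hat\nu)$ for fixed $N$. Apply Gronwall's inequality to the backward Feynman–Kac equation with terminal value $\mathbf 1_{\mathcal H_0}$, and pair the solution with $\mathbf 1_{\mathcal H_0}$. We obtain

$$E\big[e^{\beta\varepsilon^{-2}\mathcal I(q)};\,H_{TN^2}\in\mathcal H_0\big]\le\exp\big(C\beta^2F^2\|q\|^2+TN^{1-\delta}\big).$$

Now use Markov's inequality with $\beta=\pm\Theta^{1/2}/(F\|q\|)$. ∎

## 7. The error terms vanish

Let $P_t=e^{t\mathcal K}$. Define

$$\sigma=\inf\{t:\|h_t\|_\infty\ge K\}\wedge TN^2,\qquad\mathcal M_t(x)=\int_0^{t\wedge\sigma}\sum_yP_{t-s}(x,y)\,dM_s(y).$$

**Proposition 7.1.** *In probability,*

$$\max_{t\in\mathbb N,\ t\le\sigma}\|Y_t-P_tY_0-\mathcal M_t\|_\infty\to0.$$

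*Moreover, the relative entropy of the law of $\eta(t)$ with respect to $\mu$ is $O(N^{1-\delta})$, uniformly for $2N^{6/5}\le t\le TN^2$.*

*Proof. Step 1: kernels and martingales.* The kernel $P_t$ is the convolution of a probability kernel with that of a simple symmetric walk of rate $p(1)/2$. Let $\nabla^r$ denote an increment of length $r$ in $x$. For $t\le TN^2$, the standard estimates for the simple walk give

$$\begin{gathered}\|P_t(x,\cdot)\|_{\ell^2}^2\le C(1+t)^{-1/2},\qquad\|\nabla^rP_t(x,\cdot)\|_{\ell^2}^2\le Cr^2(1+t)^{-3/2},\\ \|\nabla^rP_t(x,\cdot)\|_{\ell^1}\le Cr(1+t)^{-1/2}.\end{gathered}\tag{7.1}$$

In particular, $\int_0^{TN^2}\|\nabla^rP_t(x,\cdot)\|^2_{\ell^2}\,dt\le Cr$.

Let $q$ be deterministic with $|q|\le2$. The martingale $\int_0^{\cdot\wedge\sigma}\sum_yq_s(y)dM_s(y)$ has jumps at most $C\varepsilon$ and bracket at most $C\varepsilon^2\|q\|^2$. Bernstein's inequality for martingales gives

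$$P\Big(\Big|\int_0^\sigma\sum_yq_s(y)\,dM_s(y)\Big|>b\,\varepsilon(1+\|q\|)\Big)\le2e^{-cb}\qquad(b\ge1).\tag{7.2}$$

*Step 2: a restart time.* Let $\mu^t$ be the law of $\eta(t)$. For any positive reference measure $\nu'$, with $f_t=d\mu^t/d\nu'$, the inequality $\log x\le2(\sqrt x-1)$ gives

$$\frac d{dt}\operatorname{Ent}(\mu^t|\nu')\le2\langle\sqrt{f_t},L\sqrt{f_t}\rangle_{\nu'}.\tag{7.3}$$

Since $\mu$ is invariant for $S$,

$$\mu[L(g^2)]=\varepsilon\mu[\mathcal A(g^2)]\le C\|g\|\,\mathcal D_\mu(g)^{1/2}.$$

Hence $\langle g,Lg\rangle_\mu\le-c\mathcal D_\mu(g)+C\|g\|^2$. The initial entropy is at most $N\log2$. Integrating (7.3), we find a deterministic time $t_1\in[N^{6/5},2N^{6/5}]$ with

$$\mathcal D_\mu\big(\sqrt{d\mu^{t_1}/d\mu}\,\big)\le C.\tag{7.4}$$

*Step 3: good events.* For integers $t\le TN^2$, $x\in\mathbb T_N$ and $1\le r\le N$, consider the kernels $P_{t-s}(x,y)$ and $\nabla^rP_{t-s}(x,y)$, restricted to $0\le s\le t-N^{2/3}$. Call their further restrictions to $s\le t_1$ *early*, and to $s>t_1$ *late*. There are polynomially many such kernels. Define four events.

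- **(G1)** Each $H(x)$ has total variation at most $\log^2N$ on each interval $[j,j+1]\subset[0,TN^2]$ with $j\in\mathbb N$.
- **(G2)** For all these $t,x,r$, we have $|\mathcal M_t(x)|\le C\varepsilon(1+t)^{1/4}\log^2N$ and $|\nabla^r\mathcal M_t(x)|\le C\sqrt{r/N}\log^2N$.
- **(G3)** $|\mathcal I(q)|\le\varepsilon N^{3a}\|q\|$ for every early kernel $q$.
- **(G4)** $|\mathcal I(q)|\le\varepsilon N^{-3a}\|q\|$ for every late kernel $q$.

Events (G1)–(G3) fail with probability smaller than any power of $N^{-1}$. For (G1) this is a Poisson tail bound, and for (G2) it is (7.2). On (G1) the process stays in $\mathcal H_0$. Since $\bar\nu(H_0)\ge e^{-CN}$, the claim for (G3) follows from Proposition 6.2 with $\Theta=N^{1+a}$. We treat (G4) in Step 5.

*Step 4: induction in time.* Let $\omega$ be small. We claim that on (G1)–(G4), for all integers $1\le t\le\sigma$,

$$\|Y_t-P_tY_0-\mathcal M_t\|_\infty\le C\omega^2,\qquad|\nabla^rh_t|\le\Gamma\sqrt{r/N}+\omega r/\sqrt t .\tag{7.5}$$

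For $t\le t_1$ the argument does not use (G4).

The process is regular at times $s\le1$, since $|\nabla^rh|\le\varepsilon r$. By (G1), the bound (7.5) at an integer $j$ implies regularity on $[j,(j+1)\wedge\sigma]$. So in proving (7.5) at time $t$ we may assume regularity on $[0,t]$.

Apply Duhamel's formula to (5.2), and split $Y_t-P_tY_0-\mathcal M_t$ into five parts. In the last three, time is restricted to $s\le t-N^{2/3}$. Up to a constant factor, the parts are bounded as follows.

| Part | Supremum | Increment $\nabla^r$ |
|---|---|---|
| The $G$ term | $\varepsilon$ | $\varepsilon$ |
| The $w$ term for $s>t-N^{2/3}$ | $N^{-1/3}$ | $\min\{N^{-1/3},rN^{-2/3}\}$ |
| The error in replacing $W\tau w$ by $\mathcal X$ | $\omega^2$ | $\omega^2r/\sqrt t$ |
| The early part of the $\mathcal X$ term | $N^{3a-1/5}$ | $N^{3a-1/15}r/\sqrt t$ |
| The late part of the $\mathcal X$ term | $N^{-3a}$ | $N^{-3a}\sqrt{r/N}$ |

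The first row follows by summation by parts and the $\ell^1$ bound in (7.1).

The second row uses only $|W\tau w|\le C$ and (7.1). The minimum there is at most $\sqrt{r/N}$.

The third row follows from Lemma 6.1. Indeed, splitting at $t/2$ gives $\int_0^t\vartheta(s)(t-s)^{-1/2}ds\le C\omega^2t^{-1/2}$.

For the fourth row use (G3). The undifferentiated kernel has $\|q\|^2\le Ct_1^{1/2}$. Considering $t\le2t_1$ and $t>2t_1$ separately, the differentiated kernel has

$$\|q\|^2\le Cr^2\int_0^{t_1\wedge(t-N^{2/3})}(t-s)^{-3/2}ds\le Cr^2N^{-1/3}\,t_1/t .$$

The fifth row follows from (G4), with $\|q\|^2\le CN$ and $\|q\|^2\le Cr$ respectively.

The first column proves the first bound in (7.5). For the second bound, approximate $\mathsf e_\lambda(\mathfrak h_0)$ uniformly within $\omega^2$ by a smooth function. Then (7.1) gives

$$|\nabla^rP_tY_0|\le C_\omega r/N+C\omega^2r/\sqrt t .$$

The inverse of $\mathsf e_{\lambda_N}$ is uniformly Lipschitz on the relevant range. Together with (G2) and the table, this gives

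$$|\nabla^rh_t|\le C\sqrt{r/N}\log^2N+C\omega^2r/\sqrt t .$$

This closes the induction when $C\omega\le1$.

*Step 5: entropy at time $t_1$.* On (G1)–(G3) we have $\sigma>t_1$. Indeed, at integer times $t\le t_1\wedge\sigma$, (7.5) and (G2) show that $Y_t$ is within $C\omega^2$ of $[\min Y_0,\max Y_0]$. For small $\omega$, (G1) then prevents $\|h\|_\infty$ from reaching $K$. So $H_{t_1}$ is regular with probability at least $1-N^{-1}$.

Partition $\mathbb T_N$ into intervals $\Lambda$ with lengths between $N^{1/3}$ and $2N^{1/3}$. Split $\operatorname{Ent}(\mu^{t_1}|\mu)$ into the relative entropy of the particle counts in these intervals and the conditional relative entropy given the counts. By (1.2) and (7.4), the conditional part is at most $CN^{2/3}$.

Let $u_\Lambda$ be the average of $\bar\eta$ over $\Lambda$. The $\mu$-probability of a possible vector of counts is at least its Bernoulli$(\rho_N)$ probability. By the usual lower bound on binomial probabilities, this is at least

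$$\prod_\Lambda(\#\Lambda+1)^{-1}\exp(-C\,\#\Lambda\,u_\Lambda^2).$$

By (6.1) at time $t_1$, the relative entropy of the counts is therefore at most

$$E\sum_\Lambda\big(\log N+C\,\#\Lambda\,u_\Lambda^2\big)\le CN^{2/3}\Gamma^2+CN^2/t_1\le CN^{4/5}.$$

Since $|\log(d\mu/d\nu)|\le2\|\Phi\|_\infty\le CN^{1/2}$, we conclude that

$$\operatorname{Ent}(\mu^{t_1}|\nu)\le CN^{4/5}.\tag{7.6}$$

Let $f=d\mu^{t_1}/d\nu$ and $\Theta=N^{1-\delta}\ge N^{9/10}$. By (7.6) and Markov's inequality, $P(f(\eta(t_1))>e^{\Theta/2})\to0$. For $H\in\mathcal H_0$ with $f(\eta(H))\le e^{\Theta/2}$, we have

$$P(H_{t_1}=H)\le CN^3e^{\Theta/2}\,\bar\nu(H).$$

The Markov property, Proposition 6.2 and a union bound now show that (G4) has probability tending to one.

Thus (7.5) holds up to $\sigma$ with probability tending to one. Since $\omega$ is arbitrary, this proves the first assertion. The second follows from (7.6), (7.3), (4.1) and the bound on $\log(d\mu/d\nu)$. ∎

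## 8. Proof of the theorem

Put $\widetilde Y_t=P_tY_0+\mathcal M_t$, so that $d\widetilde Y_t=\mathcal K\widetilde Y_t\,dt+dM_{t\wedge\sigma}$. We view this field in the macroscopic coordinates $(t/N^2,(x-\mathsf vt)/N)$.

**Tightness.** By the invariance principle for the walk, $P_tY_0$ converges uniformly in these coordinates to the heat flow of $\mathsf e_\lambda(\mathfrak h_0)$.

For $s<t\le t'$, the kernel $P_{t'-s}(x',\cdot)$ is the average of $P_{t-s}(Z,\cdot)$, where $Z$ is the position at time $t'-t$ of the walk started from $x'$. Jensen's inequality and (7.1) give

$$\big\|\mathbf 1_{s<t'}P_{t'-s}(x',\cdot)-\mathbf 1_{s<t}P_{t-s}(x,\cdot)\big\|^2\le C\big(|x'-x-\mathsf v(t'-t)|+|t'-t|^{1/2}\big).$$

By (7.2), for every $k$,

$$\|\mathcal M_{t'}(x')-\mathcal M_t(x)\|_{L^k}\le C_k\,\varepsilon\big(1+|x'-x-\mathsf v(t'-t)|+|t'-t|^{1/2}\big)^{1/2}.\tag{8.1}$$

Interpolate $\widetilde Y$ from the grid $(t,x+\lfloor\mathsf vt\rfloor)$, with $t$ and $x$ integers. By Kolmogorov's criterion, the rescaled interpolation is tight in $C([0,T]\times\mathbb T)$. By Proposition 7.1 and (G1), its uniform distance from $Y$ up to time $\sigma$ tends to zero in probability.

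Let $(Y^\infty,\bar\sigma)$ be a subsequential limit in law of this field together with $\sigma/N^2$.

**The martingale problem.** For $\varphi\in C^\infty(\mathbb T)$, put $\varphi_t(x)=\varphi((x-\mathsf vt)/N)$. Then, uniformly,

$$(\partial_t+\mathcal K^*)\varphi_t=N^{-2}\big(D(\varphi'')_t+o(1)\big).$$

The martingale part of $N^{-1}\sum_x\varphi_t(x)\widetilde Y_t(x)$ has bracket

$$N^{-3}\int_0^{t\wedge\sigma}\sum_x\varphi_s(x)^2W_s(x)^2\sum_{z>0}p(z)z^2\big(\eta_x(s)-\eta_{x+z}(s)\big)^2ds+O(\varepsilon).$$

For $s\ge2N^{6/5}$, the entropy relative to $\mu$ is $o(N)$ by Proposition 7.1. Also $\mu$ is at most $N+1$ times the Bernoulli$(\rho_N)$ measure. The entropy inequality and Hoeffding's inequality therefore give

$$E\Big|N^{-1}\sum_{x\in\Lambda}\big((\eta_x(s)-\eta_{x+z}(s))^2-2\chi\big)\Big|\to0,$$

uniformly in such $s$ and in arcs $\Lambda$. Earlier times contribute $o(1)$ to the bracket.

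Up to $\sigma$, the weight $\varphi^2W^2$ is bounded and asymptotically equicontinuous. Approximating it by step functions in space, we may replace $(\eta_x-\eta_{x+z})^2$ by $2\chi$ in the bracket.

The martingales have bounded brackets and vanishing jumps, so all their moments are bounded. We may therefore pass to the limit, using (8.1) to replace $\widetilde Y$ by its interpolation. In the filtration generated by $(Y^\infty_t,t\wedge\bar\sigma)$, the process

$$\langle Y^\infty_t,\varphi\rangle-\langle Y^\infty_0,\varphi\rangle-D\int_0^t\langle Y^\infty_s,\varphi''\rangle\,ds$$

is a continuous martingale with bracket

$$2D\chi\int_0^{t\wedge\bar\sigma}\big\langle(1+\lambda Y^\infty_s)^2,\varphi^2\big\rangle\,ds .$$

By the representation theorem for such martingales ([KS]; see also [BG]), an extension of the probability space carries a white noise $\xi$ for which $Y^\infty$ solves (1.1) up to time $\bar\sigma$. By pathwise uniqueness, $Y^\infty=\mathsf e_\lambda(\mathfrak h)$ on $[0,\bar\sigma]$, where $\mathfrak h$ is the KPZ solution driven by $\xi$.

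**Removing the stopping time.** Realize the subsequential convergence almost surely. If $\sigma<TN^2$, then $\|h_\sigma\|_\infty\ge K$. So on the event $\{\sup_{[0,T]\times\mathbb T}|\mathfrak h|<K-1\}$ we have $\sigma=TN^2$ for all large $N$, and $\mathfrak h^N\to\mathfrak h$ uniformly.

The law of $\mathfrak h$ does not depend on $K$, and $\mathfrak h$ is continuous. Hence the probability of this event tends to one as $K\to\infty$. Every subsequence has a further subsequence to which this argument applies, so $\mathfrak h^N\to\mathfrak h$ in law. ∎
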